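\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textheight=23cm,textwidth=16cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\QP}{\mathrm{QP}}

\title{Hardness of approximating nondeterministic\\ communication complexity within any polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The nondeterministic communication complexity $N(M)$ of a Boolean matrix $M$ is the logarithm of the number of all-one rectangles needed to cover its ones. For deterministic communication, the log-rank conjecture predicts that an easily computed quantity determines the complexity up to a polynomial. We prove that no such quantity exists for nondeterministic communication, unless NP has quasi-polynomial time algorithms. More precisely, given a total $2^n\times 2^n$ matrix $M$, it is quasi-NP-hard to distinguish $N(M)=O(\log n)$ from $N(M)\geq 2^{(\log n)^{1/5}}$. To our knowledge, the gaps known before were at most a fixed power. It follows that Boolean rank, biclique cover and edge clique cover cannot be approximated within a factor quasi-polynomial in the optimum, even when the optimum is polylogarithmic in the size of the input. The proof combines a zero-knowledge encoding of satisfiability, which allows every entry of the matrix to be specified, with a structure theorem for families of low-degree polynomials in which any two members agree somewhere.
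\end{abstract}

\section{Introduction}

A {\em communication problem} on $n$ bits is a total Boolean function of two arguments, usually given by its matrix
\[
M:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}.
\]
A {\em rectangle} of $M$ is a product of a set of rows and a set of columns on which $M$ equals $1$. The {\em Boolean rank} $\br(M)$ is the minimum number of rectangles covering the ones of $M$, and
\[
N(M)=\log\br(M)
\]
is, up to rounding, the {\em nondeterministic communication complexity} of $M$ \cite{KN97}. The Boolean rank is also the biclique cover number of a bipartite graph. It gives lower bounds for nondeterministic automata and for extended formulations, and it is the objective of exact Boolean matrix factorization (see \cite{P26} for a survey).

\medskip
In the deterministic model of Yao \cite{Y79}, the log-rank conjecture of Lov\'asz and Saks \cite{LS88} asserts that the complexity is polynomially related to the logarithm of the real rank, which is computed by Gaussian elimination. In the nondeterministic model, the fractional cover number gives $N(M)$ up to an additive $O(\log n)$ \cite{KKN95}, but its definition ranges over all rectangles. This leads to the question studied here: {\em Is there an efficiently computable parameter of $M$ that is polynomially related to $N(M)$?}

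\medskip
Computing the Boolean rank is NP-hard \cite{O77}, and remains so when the rank is logarithmic in the size of the matrix \cite{CIK16} (see \cite{CPP16} for edge clique covers). Inapproximability has been derived from graph coloring \cite{S90,GH07,CHHK14}. The strongest result of this kind is due to Chalermsook, Heydrich, Holm and Karrenbauer \cite{CHHK14}: for every $\varepsilon>0$, it is NP-hard to approximate $\br(M)$ within $2^{(1-\varepsilon)n}$, and the factor becomes $2^{(1-o(1))n}$ under a stronger assumption. This is nearly optimal as a function of $n$. However, the matrices produced have large rank in both cases, and after taking logarithms the two cases differ by at most a fixed power. As far as we know, it was not excluded that one could compute in polynomial time a number between $N(M)$ and $N(M)^{10}$.

\medskip
The corresponding problem in the deterministic model was studied by Kushilevitz and Weinreb \cite{KW09}, and exact computation was recently proved NP-hard \cite{HIL25,GHM25}. Hirahara, Ilango and Loff \cite{HIL25} describe hardness of approximation up to even a small exponent as a distant goal in that model. In this paper we obtain hardness for every exponent in the nondeterministic model, and so answer the above question in the negative.

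\subsection{Results}

\subsubsection{Communication complexity}

We give a deterministic reduction that maps a 3-CNF formula $\Phi$ of size $m$, in time $m^{(\log m)^{o(1)}}$, to a total $2^n\times 2^n$ matrix $M$ such that
\[
\begin{array}{lcl}
\text{$\Phi$ is satisfiable}&\Rightarrow& N(M)=O(\log n),\\[1mm]
\text{$\Phi$ is not satisfiable}&\Rightarrow& N(M)\geq 2^{(\log n)^{1/5}}.
\end{array}
\]
Let $\QP$ be the class of problems solvable in deterministic quasi-polynomial time. If $\NP\not\subseteq\QP$, then no parameter computable in time quasi-polynomial in the size of $M$ is polynomially related to $N(M)$, even if factors $\log n$ are allowed in the relation.

\medskip
The main difficulty is that $M$ must be total. A coloring problem is naturally a {\em partial} matrix, with ones on the diagonal and zeros on the edges. A reduction has to fill in the other entries without knowing the coloring, and each one that it writes must then be covered. We first encode $\Phi$ so that a random solution is uniformly distributed on every small window that we use. The reduction can then find out by itself whether two rows are satisfied by a common solution. The rows are described by few equations of low degree, so if one solution satisfies both rows then many do, and a small sample of solutions covers all the ones.

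\subsubsection{Boolean rank and clique covers}

In terms of the order $R=2^n$ of the matrix, it is hard to distinguish
\[
\br(M)\leq(\log R)^{O(1)}\qquad\text{from}\qquad \br(M)\geq 2^{2^{(\log\log R)^{1/5}}}.
\]
Hence no efficient algorithm approximates the Boolean rank within a factor quasi-polynomial in $\br(M)\log R$. The same holds for the minimum number of cliques covering the edges of a graph.

\subsubsection{Agreeing families of polynomials}

The lower bound rests on the following combinatorial statement. Let $K$ be a large power of two, and consider the polynomial maps of a suitable degree $d=\Theta(\log^2K)$ from a Boolean cube to a set of $K^8$ values. If any two members of a family $\calA$ of such maps agree at some point, then there is a list of at most $2K$ pairs (point, value) such that the members of $\calA$ realizing none of these pairs have measure at most $2^{-K}$.

\medskip
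For families of arbitrary functions, theorems of this type were proved by Dinur, Friedgut and Regev \cite{DFR08} and by Keevash, Lifshitz, Long and Minzer \cite{KLLM23}. Replacing all functions by low-degree polynomials is the idea of the short code \cite{BGH15,DG15}. The closest result that we know is that of Dinur, Harsha, Srinivasan and Varma \cite{DHSV15}, who treat maps with three values and use a degree logarithmic in the inverse of the measure. For our purpose, it is essential that the degree is polynomial in the double logarithm.

\subsection{Notations and basic definitions}

Logarithms are in base two, and $[k]=\{1,\dots,k\}$. The whole construction depends on an integer $\ell\geq16$, from which we set
\[
K=2^\ell,\quad t=4K,\quad r=8\ell,\quad q=2^r=K^8,\quad s=\ell+4,\quad h=2s,\quad d=rh.
\]
Observe that $2t<2^s$, that $2^h=256K^2$ exceeds both $t^2$ and $rt$, and that $d=O(\ell^2)$.

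\medskip
Given a finite set $X$ of variables, $P_i=P_i(X)$ is the space of functions $\F_2^X\to\F_2$ of degree at most $i$. Monomials are multilinear, and are identified with sets of variables. We put $\calP=\calP(X)=P_d^r$; its members are maps $\F_2^X\to\F_2^r$. The standard basis of $\F_2^r$ is $b_1,\dots,b_r$. We fix an additive identification of $\F_2^r$ with the field $\F_q$, so that $\calP$ is also the space of multilinear polynomials of degree at most $d$ with coefficients in $\F_q$.

\medskip
The {\em measure} of $\calA\subseteq\calP$ is $|\calA|/|\calP|$, and the norms $\|\cdot\|_p$ refer to the uniform distribution. A {\em density} is a non-negative function $\varphi$ on $\calP$ of mean $1$. We write $\E_\varphi$ and $\Pr_\varphi$ for the distribution that it defines.

\medskip
We use two standard facts. A non-zero member of $P_i$ takes the value $1$ on at least a fraction $2^{-i}$ of the points. The evaluations at any $2^i$ or fewer distinct points are linearly independent on $P_i$. In particular, a uniform polynomial of $P_i$, with $i\geq h$, takes independent uniform values on any set of at most $2^h$ points.

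\subsection{Organization}

Section~\ref{sec:agree} proves the theorem on agreeing families. Section~\ref{sec:upper} defines the matrix and bounds its rank from above, and Section~\ref{sec:lower} bounds it from below. The hardness results are derived in Section~\ref{sec:hard}, and Section~\ref{sec:conclusion} lists what remains open.

\section{Agreeing families of polynomials}\label{sec:agree}

In this section we fix $X$ and a set $\calE\subseteq P_3$ whose set $Z\subseteq\F_2^X$ of common zeros is not empty.

\begin{definition}
A family $\calA\subseteq\calP$ is {\em agreeing} if for all $f,f'\in\calA$ there is $a\in Z$ with $f(a)=f'(a)$.
\end{definition}

\subsection{Linear forms of low rank}

The {\em $(i,j)$-rank} of a linear form $\beta$ on $P_{i+j}$ is the rank of the bilinear form $(g,e)\mapsto\beta(ge)$ on $P_i\times P_j$. An evaluation has rank one. We need a converse, which is close to a theorem of Dinur and Guruswami \cite{DG15} but concerns two factors of very different degrees. We prove it by the flat extension argument from the theory of moments \cite{CF96}.

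\begin{lemma}\label{lem:vanish}
Let $i,j\geq s$, and let $\beta$ be a linear form on $P_{i+j}$ of $(i,j)$-rank less than $2^s$. If $\beta$ vanishes on $P_{2s-1}$ then $\beta=0$.
\end{lemma}

\begin{proof}
Otherwise, let $\mu$ be a monomial of minimum degree $k$ with $\beta(\mu)=1$. Since $2s\leq k\leq i+j$, we can write $k=k_1+k_2$ with $s\leq k_1\leq i$ and $s\leq k_2\leq j$. Let $\nu$ and $\nu'$ be divisors of $\mu$ of degree $k_1$. The product $\nu\cdot(\mu/\nu')$ is $\mu$ if $\nu=\nu'$, and has smaller degree if not. So the bilinear form contains an identity matrix of order $\binom{k}{k_1}\geq\binom{2s}{s}\geq2^s$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:points}
A linear form $\beta$ on $P_d$ of $(h,d-h)$-rank at most $t$ is a sum of at most $t$ evaluations.
\end{lemma}

\begin{proof}
Let $J$ be the space of $g\in P_s$ such that $\beta(ge)=0$ for all $e\in P_{d-h}$. Then $V=P_s/J$ has dimension at most $t$. If $g\in J$, the form $e\mapsto\beta(ge)$ on $P_{d-s}$ has $(s,d-h)$-rank at most $t$ and vanishes on $P_{d-h}\supseteq P_{2s-1}$. By Lemma~\ref{lem:vanish},
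\begin{equation}\label{eq:radical}
\forall g\in J,~\forall e\in P_{d-s},\qquad\beta(ge)=0.
\end{equation}
In particular, if $g\in J$ and $\mu$ is a monomial with $\deg g+\deg\mu\leq s$, then $g\mu\in J$.

\medskip
Order the monomials by degree, and then lexicographically. Call a monomial of $P_s$ {\em reducible} if it is congruent modulo $J$ to a sum of smaller monomials. Suppose that $\nu$ is reducible and divides $\mu\in P_s$. Multiplying the relation for $\nu$ by $\mu/\nu$ gives a member of $J$ with leading monomial $\mu$, so $\mu$ is reducible. The irreducible monomials are independent in $V$, and one of degree $s$ would have $2^s>t$ irreducible divisors. Thus every monomial of degree $s$ is reducible, and every class of $V$ has a representative in $P_{s-1}$.

\medskip
For $x\in X$ we can therefore define a linear map $T_x$ on $V$ by $T_x[g]=[xg]$ for $g\in P_{s-1}$. Let $g'\in P_{s-1}$ represent $T_x[g]$. By \eqref{eq:radical}, $\beta(x'g'e)=\beta(xx'ge)$ for all $x'\in X$ and $e\in P_{d-h}$. These values determine the class $T_{x'}T_x[g]$. Hence the maps $T_x$ commute and satisfy $T_x^2=T_x$, and $V$ is the direct sum of their joint eigenspaces. Decomposing $[1]$, we find a set $S\subseteq\F_2^X$ of size at most $t$ and polynomials $g_a\in P_{s-1}$, $a\in S$, such that
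\[
1+\sum_{a\in S}g_a\in J\qquad\text{and}\qquad (x+a_x)g_a\in J\quad\text{for all }x\in X,\ a\in S.
\]
If $e\in P_{d-s}$, then $e+e(a)=\sum_x(x+a_x)e_x$ for some $e_x\in P_{d-s}$. So \eqref{eq:radical} gives $\beta(g_ae)=\beta(g_a)e(a)$, and then $\beta(e)=\sum_{a\in S}\beta(g_a)e(a)$. The difference between the two sides of this equality is a form on $P_d$ of $(h,d-h)$-rank at most $2t<2^s$, which vanishes on $P_{d-s}$. By Lemma~\ref{lem:vanish} it is zero.
\end{proof}

\subsection{A random polynomial without zeros}

Define $\kappa:\F_2^r\to\{-1,0,1\}$ by $\kappa(v)=\one[v=b_1]-\one[v=0]$. Its Fourier coefficients are
\[
\hat\kappa(\lambda)=\E_v\kappa(v)(-1)^{\langle\lambda,v\rangle}=\frac{(-1)^{\lambda_1}-1}{q}.
\]

\begin{lemma}\label{lem:noise}
There is a random $\eta\in\calP$, which never vanishes at a point of $Z$, such that for all densities $\varphi$ and $\psi$,
\[
\E_{f,\eta}\varphi(f)\psi(f+\eta)\geq\sum_{S\subseteq Z,\ |S|\leq t}\ \E_{f\sim\varphi,\ f'\sim\psi}\ \prod_{a\in S}\kappa\big(f(a)+f'(a)\big)-2^{-t}\|\varphi\|_2\|\psi\|_2.
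\]
Here $f$ is uniform on the left, and $f$ and $f'$ are independent on the right.
\end{lemma}

\begin{proof}
For $u\in\F_2^r\setminus\{0\}$, let $\sigma(u)=b_i$ where $i$ is the first index with $u_i=1$, and let $\sigma(0)=b_1$. Choose independently and uniformly $g\in P_h^r$, $e_{ij}\in P_{d-h}$ for $1\leq i<j\leq r$, and $e'_{p,i}\in P_{d-3}$ for $p\in\calE$ and $i\in[r]$. Set
\[
\eta=\sigma(g)+\sum_{i<j}e_{ij}\,(g_ib_j+g_jb_i)+\sum_{p,i}p\,e'_{p,i}\,b_i.
\]
The first term has degree at most $rh=d$, so $\eta\in\calP$.

\medskip
Let $a\in Z$ and condition on $g(a)=u$. If $u=0$ then $\eta(a)=b_1$. If $u\neq0$, the vectors $u_ib_j+u_jb_i$ span $u^\perp$, so $\eta(a)$ is uniform on the hyperplane $\{v:\langle u,v\rangle=1\}$. In both cases $\eta(a)\neq0$. Averaging over $u$ gives $\E(-1)^{\langle\lambda,\eta(a)\rangle}=\hat\kappa(\lambda)$ for all $\lambda\neq0$. Moreover, the values of $\eta$ on any set of at most $rt$ points of $Z$ are independent.

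\medskip
The characters of $\calP$ are $\chi_\beta(f)=(-1)^{\beta(f)}$, where $\beta(f)=\sum_i\beta_i(f_i)$ and each $\beta_i$ is a linear form on $P_d$. Call $\beta$ {\em local} if
\begin{equation}\label{eq:local}
\beta(f)=\sum_{a\in S}\langle\lambda_a,f(a)\rangle,\qquad\lambda_a\neq0,
\end{equation}
for some $S\subseteq Z$ with $|S|\leq t$. This expression is then unique, and $\E\chi_\beta(\eta)=\prod_{a\in S}\hat\kappa(\lambda_a)$. We claim that $|\E\chi_\beta(\eta)|\leq2^{-t}$ for every other $\beta$.

\medskip
Suppose first that some $\beta_i$ has $(h,d-h)$-rank greater than $t$, and take $j\neq i$. The average over $e_{ij}$ (or $e_{ji}$) is zero unless $\beta_i(g_je)=\beta_j(g_ie)$ for all $e\in P_{d-h}$. Given $g_i$, this event has probability at most $2^{-t}$ over $g_j$, as required.

\medskip
Otherwise, by Lemma~\ref{lem:points}, $\beta$ has the form \eqref{eq:local} for some $S\subseteq\F_2^X$ of size at most $rt$. If some $a\in S$ is not in $Z$, choose $p\in\calE$ with $p(a)=1$ and $i$ with $(\lambda_a)_i=1$. The form $e'\mapsto\beta_i(pe')$ on $P_{d-3}$ is not zero, so the average over $e'_{p,i}$ is zero. If $S\subseteq Z$ then $|S|>t$, and $|\E\chi_\beta(\eta)|\leq(2/q)^{|S|}\leq2^{-t}$. The claim follows.

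\medskip
Finally, the left side of the lemma is $\sum_\beta\hat\varphi(\beta)\hat\psi(\beta)\E\chi_\beta(\eta)$, where $\hat\varphi(\beta)=\E_\varphi\chi_\beta$. Since $\hat\kappa(0)=0$, the local forms with a given set $S$ contribute exactly the term indexed by $S$ on the right. By Cauchy--Schwarz and Parseval, the other forms contribute at most $2^{-t}\|\varphi\|_2\|\psi\|_2$ in absolute value.
\end{proof}

\subsection{Spread distributions}

A {\em pattern} is a partial function $\tau$ from $Z$ to $\F_2^r$, seen as a set of pairs $(a,v)$. We write $f\supseteq\tau$ if $f(a)=v$ for all $(a,v)\in\tau$, and we set
\[
\theta_{a,v}(f)=\one[f(a)=v]-\frac1q,\qquad\theta_\tau=\prod_{(a,v)\in\tau}\theta_{a,v}.
\]
The next lemma is a version of the global hypercontractive inequality of Keevash, Lifshitz, Long and Minzer \cite{KLLM24}, and is proved by their replacement method. It uses Bonami's inequality \cite[Chapter 9]{O14}: {\em If $Q$ is a real multilinear polynomial of degree $k$ in independent uniform signs, and $t\geq2$, then $\|Q\|_t\leq t^{k/2}\|Q\|_2$.}

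\begin{lemma}\label{lem:moment}
Let $0\leq k\leq t$ and $Q=\sum_{|\tau|=k}c_\tau\theta_\tau$ with real coefficients. For each pattern $\pi$ with $|\pi|\leq k$, put
\[
w_\pi=\Big(\sum_{\tau\supseteq\pi}c_\tau^2\Big)^{1/2},\qquad m_\pi=(2t)^{|\pi|}\big(2\sqrt{t/q}\big)^{k-|\pi|}w_\pi.
\]
Then $\|Q\|_t^t\leq\sum_\pi m_\pi^t$ and $\sum_\pi m_\pi^2\leq(3t)^{2k}w_\emptyset^2$. In particular, $\|Q\|_t\leq(3t)^kw_\emptyset$.
\end{lemma}

\begin{proof}
Each term in the expansion of $Q^t$ involves at most $t^2$ points, so we may assume that all the values $f(a)$ are independent. Fix $a$ and real numbers $A$ and $A_v$, $v\in\F_2^r$, and let $Y=\sum_vA_v\theta_{a,v}$. This is $A_{f(a)}$ minus its mean. Hence $\E Y=0$, $\E Y^2\leq\sum_vA_v^2/q$ and $\E Y^t\leq\sum_v(2A_v)^t$. Recall that $t$ is even. Since $\binom ti\leq t^i/i!$ and $\sum_{i\geq2}1/i!<1$, we have
\[
(A+Y)^t\leq A^t+tA^{t-1}Y+A^{t-2}(tY)^2+(tY)^t.
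\]
If the $\varepsilon_{a,v}$ are independent uniform signs, then
\[
\E\Big(A+\frac{2}{\sqrt q}\sum_v\varepsilon_{a,v}A_v\Big)^t\geq A^t+\frac4q\binom t2A^{t-2}\sum_vA_v^2\geq A^t+t^2A^{t-2}\E Y^2.
\]
Together, these inequalities give
\[
\E(A+Y)^t\leq\E\Big(A+\frac{2}{\sqrt q}\sum_v\varepsilon_{a,v}A_v\Big)^t+\sum_v(2tA_v)^t.
\]
We apply this to each point $a$ in turn, conditioning on all the other variables, and obtain
\[
\E Q^t\leq\sum_\pi\E\Big((2t)^{|\pi|}\sum_{\tau\supseteq\pi}c_\tau\prod_{(a,v)\in\tau\setminus\pi}\frac{2\varepsilon_{a,v}}{\sqrt q}\Big)^t.
\]
By Bonami's inequality, the term indexed by $\pi$ is at most $m_\pi^t$. The second assertion holds because $m_\pi\leq(2t)^kw_\pi$ and $\sum_\pi w_\pi^2=2^kw_\emptyset^2$. The third follows from the first two.
\end{proof}

\begin{lemma}\label{lem:level}
Let $Z'\subseteq Z$, and let $\varphi\leq2^t$ be a density such that $\Pr_\varphi[f\supseteq\pi]\leq2q^{-|\pi|/2}$ for every pattern $\pi$ on $Z'$ of size at most $t$. Then, for $1\leq k\leq t$,
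\[
\sum_{\tau\text{ on }Z',\ |\tau|=k}\big(\textstyle\E_\varphi\theta_\tau\big)^2\leq10^{-k}.
\]
\end{lemma}

\begin{proof}
All patterns in this proof are on $Z'$. Take $c_\tau=\E_\varphi\theta_\tau$ in Lemma~\ref{lem:moment}, so that the sum to be bounded is $w_\emptyset^2=\E_\varphi Q$. Since $\varphi\leq2^t$, every function $Q'$ satisfies $(\E_\varphi Q'^2)^{1/2}\leq(\E_\varphi Q'^t)^{1/t}\leq2\|Q'\|_t$.

\medskip
Let $|\pi|=j\leq k$ and $Q_\pi=\sum_{\tau\supseteq\pi}c_\tau\theta_{\tau\setminus\pi}$. Then $w_\pi^2=\E_\varphi[\theta_\pi Q_\pi]$, and $\|Q_\pi\|_t\leq(3t)^{k-j}w_\pi$ by Lemma~\ref{lem:moment}. From $\theta_{a,v}^2\leq\one[f(a)=v]+1/q$ we get $\E_\varphi\theta_\pi^2\leq2(2q^{-1/2})^j$. As $q=K^8$, Cauchy--Schwarz yields
\[
w_\pi\leq3\,(3t)^{k-j}\big(\sqrt2/K^2\big)^j.
\]
With $t=4K$, this gives
\[
m_\pi\leq3\Big(\frac{8\sqrt2}{K}\Big)^j\Big(\frac{48}{K^{5/2}}\Big)^{k-j}\leq\Big(\frac{36}{K}\Big)^k\qquad\text{and}\qquad\sum_\pi m_\pi^2\leq9\,(3t)^{4k}\leq2^{tk}.
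\]
Therefore $\|Q\|_t^t\leq(36/K)^{k(t-2)}2^{tk}\leq(12/\sqrt K)^{tk}$. Since $K\geq2^{16}$, we conclude that $\E_\varphi Q\leq2(12/\sqrt K)^k\leq10^{-k}$.
\end{proof}

Spread distributions are obtained by the usual maximization, as in \cite{ALWZ21,KZ24}.

\begin{lemma}\label{lem:core}
If $\calB\subseteq\calP$ has measure at least $2^{-K}$, there is a pattern $\tau$ of size at most $K$ with the following properties. The family $\calB_\tau=\{f\in\calB:f\supseteq\tau\}$ has measure at least $2^{-2K}$, and every pattern $\pi$ on $Z\setminus\dom\tau$ of size at most $t$ satisfies $\Pr[f\supseteq\pi\mid f\in\calB_\tau]\leq q^{-|\pi|/2}$.
\end{lemma}

\begin{proof}
Among the patterns of size at most $2t$, choose $\tau$ maximizing $q^{|\tau|/2}\Pr[f\supseteq\tau\mid f\in\calB]$. The maximum is at least $1$, and it is at most $2^Kq^{-|\tau|/2}$. So $q^{|\tau|/2}\leq2^K$, which gives both $|\tau|\leq K$ and the bound on the measure. The last property follows by comparing $\tau$ with $\tau\cup\pi$.
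\end{proof}

\subsection{Short lists}

We say that $f$ {\em meets} a set $L\subseteq Z\times\F_2^r$ if $f(a)=v$ for some $(a,v)\in L$. The {\em points} of $L$ are the first coordinates of its members.

\begin{theorem}[Agreeing families]\label{thm:list}
For every agreeing family $\calA\subseteq\calP$ there is a set $L\subseteq Z\times\F_2^r$, of size at most $2K$ and with at most $K$ points, such that the members of $\calA$ not meeting $L$ have measure less than $2^{-K}$.
\end{theorem}

\begin{proof}
If $\calA$ has measure less than $2^{-K}$, take $L=\emptyset$. Otherwise, let $\tau$ be given by Lemma~\ref{lem:core} for $\calA$, and let $L$ consist of the pairs $(a,v)$ and $(a,v+b_1)$ with $(a,v)\in\tau$. Suppose that the family $\calA'$ of members not meeting $L$ has measure at least $2^{-K}$, and let $\tau'$ be given by Lemma~\ref{lem:core} for $\calA'$.

\medskip
Let $\calC'=\calA'_{\tau'}$. Let $\calC$ be the set of $f\in\calA_\tau$ such that $f(a)\notin\{v,v+b_1\}$ whenever $(a,v)\in\tau'$ and $a\notin\dom\tau$. This condition removes at most a fraction $2Kq^{-1/2}\leq1/2$ of $\calA_\tau$. So the densities $\varphi$ and $\psi$ of the uniform distributions on $\calC$ and $\calC'$ are at most $2^{2K+1}$, and both satisfy the hypotheses of Lemma~\ref{lem:level} for
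\[
Z'=Z\setminus(\dom\tau\cup\dom\tau').
\]
By construction, $\kappa(f(a)+f'(a))=0$ for all $f\in\calC$, $f'\in\calC'$ and $a\in Z\setminus Z'$. Thus only the sets $S\subseteq Z'$ contribute to the sum in Lemma~\ref{lem:noise}. The empty set contributes $1$.

\medskip
For the sets of size $k\geq1$, we use the identity
\[
\kappa\big(f(a)+f'(a)\big)=\sum_v\theta_{a,v}(f)\big(\theta_{a,v+b_1}(f')-\theta_{a,v}(f')\big).
\]
Fix a linear order on $Z'$. Given $T\subseteq[k]$ and a pattern $\pi$ on $Z'$ of size $k$, let $\pi^T$ be obtained from $\pi$ by adding $b_1$ to its $i$th value for each $i\in T$. The sets of size $k$ contribute
\[
\sum_{T\subseteq[k]}(-1)^{k-|T|}\sum_{|\pi|=k}\textstyle(\E_\varphi\theta_\pi)(\E_\psi\theta_{\pi^T}).
\]
Each map $\pi\mapsto\pi^T$ is a bijection. By Cauchy--Schwarz and Lemma~\ref{lem:level}, this expression is at most $2^k10^{-k}$ in absolute value. Lemma~\ref{lem:noise} now gives
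\[
\E_{f,\eta}\varphi(f)\psi(f+\eta)\geq1-\sum_{k\geq1}5^{-k}-2^{-4K}2^{2K+1}>0.
\]
So there are $f\in\calC$ and $f'\in\calC'$ whose difference has no zero in $Z$. This is impossible, because both belong to $\calA$.
\end{proof}

\section{Upper bound for satisfiable formulas}\label{sec:upper}

A 3-CNF formula is {\em regular} if each clause contains three distinct variables and each variable occurs in exactly five clauses. We start from the PCP theorem, in the form given by Feige \cite{F98}: {\em There are $\varepsilon>0$ and a polynomial time reduction from 3SAT to regular formulas, under which satisfiable formulas remain satisfiable and the others become far.} Here {\em far} means that every assignment falsifies at least a fraction $\varepsilon$ of the clauses.

\medskip
Let $\Phi$ be a regular formula with $m\geq K^5$ clauses. From now on, $\ell$ is larger than a suitable absolute constant.

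\subsection{Masking the formula}

The following encoding is a simple instance of the secret sharing used in zero-knowledge proofs and private circuits \cite{DFKNS92,ISW03}. Replace each variable $z$ of $\Phi$ by three {\em shares} $z^1,z^2,z^3$, whose sum stands for $z$. A clause $C$ on the variables $z_1,z_2,z_3$ is true if and only if $\prod_i(z_i+c_i)=0$, for some constants $c_i\in\F_2$. Put $u_i^1=z_i^1+c_i$, $u_i^2=z_i^2$ and $u_i^3=z_i^3$. Introduce a new variable $w_{C,\{\alpha,\alpha'\}}$, called a {\em pad}, for each pair of distinct triples $\alpha,\alpha'\in[3]^3$. For every $\alpha\in[3]^3$, write the equation
\[
u_1^{\alpha_1}u_2^{\alpha_2}u_3^{\alpha_3}+\sum_{\alpha'\neq\alpha}w_{C,\{\alpha,\alpha'\}}=0.
\]
Let $\calS$ be the system of these $27m$ equations. Each of them has degree three and $29$ variables.

\medskip
The sum of the $27$ equations of $C$ is the equation $\prod_i(z_i+c_i)=0$. Hence, if $\Phi$ is far, every assignment violates at least a fraction $\varepsilon/27$ of $\calS$. Conversely, in a connected graph the edges can be labeled in $\F_2$ so as to have any prescribed sums at the vertices, provided that these add up to zero. So if the shares encode an assignment satisfying $C$, the equations of $C$ can be solved for the pads.

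\medskip
When $\Phi$ is satisfiable, we fix a satisfying assignment and define a {\em random solution} of $\calS$ in two steps. First, the shares are chosen uniformly subject to their sums. Then the pads are chosen uniformly subject to $\calS$.

\begin{definition}
A sequence of equations of $\calS$ is {\em scattered} if the clauses from which its terms come are pairwise variable-disjoint.
\end{definition}

\begin{lemma}\label{lem:zk}
Suppose that $\Phi$ is satisfiable. Let $\calE$ be the union of two scattered sequences, let $X$ be the set of its variables, and let $p_1,\dots,p_k\in P_d(X)$. If some solution of $\calE$ in $\F_2^X$ is a common zero of the $p_i$, then the random solution of $\calS$ is a common zero of the $p_i$ with probability at least $2^{-3kd}$.
\end{lemma}

\begin{proof}
We first show that the restriction to $X$ of the random solution is uniform on the solutions of $\calE$. The set $X$ contains at most two shares of each variable, so the shares in $X$ are independent and uniform. Condition on all the shares, and consider a clause $C$. At most two of its equations are in $\calE$. Any values of their pads that satisfy them extend to a solution of the $27$ equations of $C$, since the other triples induce a connected graph. A projection of a uniform distribution on an affine space is uniform on the image, so the pads in $X$ are uniform subject to $\calE$.

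\medskip
Each equation of $\calE$ has a pad occurring in no other equation of $\calE$. Solving for these pads, we see that the solutions of $\calE$ are parametrized bijectively by the remaining variables, through polynomials of degree at most three, and that the restriction is indeed uniform. In these parameters, $\prod_i(1+p_i)$ is a non-zero polynomial of degree at most $3kd$. The lemma follows.
\end{proof}

\subsection{The matrix}

Consider the following game. An equation of $\calS$ and one of its variables are chosen uniformly. The first player receives the equation and returns a solution of it. The second receives the variable and returns a value. They win if their answers are consistent. If $\Phi$ is far, they win with probability at most $1-\varepsilon/(27\cdot29)$. We use the parallel repetition theorem of Raz \cite{R98}: {\em If a two-player game has value at most $1-\delta$ and at most $A$ possible answers, then its $B$-fold repetition has value at most $\gamma^B$, where $\gamma<1$ depends only on $\delta$ and $A$.} So there is an absolute integer constant $B_0$ such that, for $B=B_0K$,
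\begin{equation}\label{eq:raz}
\text{$\Phi$ is far}\quad\Rightarrow\quad\text{the $B$-fold repeated game has value at most $2^{-2K}$.}
\end{equation}

\medskip
A {\em block} is a sequence of $B$ equations of $\calS$, each with one {\em marked} variable. A {\em frame} $\omega$ is a sequence of $K$ blocks, and it is {\em scattered} if its $BK$ equations are. A clause shares a variable with at most $13$ clauses, itself included. Since $m\geq K^5$, a uniform frame is scattered with probability at least $1/2$.

\medskip
Let $\omega$ be a scattered frame. Its equations have pairwise disjoint sets of variables, and we denote their union by $X(\omega)$. For $j\in[K]$, let $Y_j$ be the set of unmarked variables of block $j$, and let $X_j=X(\omega)\setminus Y_j$. Fix once and for all distinct elements $y_1,\dots,y_K$ of $\F_q$. Let $W(\omega)$ be the $\F_q$-vector space of polynomials
\[
G(x,y)=\sum_{\mu\subseteq X(\omega),\ |\mu|\leq d}p_\mu(y)\,x^\mu
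\]
in which each $p_\mu\in\F_q[y]$ has degree at most $d$, and $p_\mu(y_j)=0$ whenever $\mu$ intersects $Y_j$. The polynomial $G_j(x)=G(x,y_j)$ involves only the variables of $X_j$.

\begin{definition}
The rows and the columns of $M$ are the pairs $(\omega,G)$ with $\omega$ scattered and $G\in W(\omega)$. An assignment $a$ {\em fulfills} $(\omega,G)$ if it satisfies the equations of $\omega$ and $G(a,y)$ is the zero polynomial in $y$. The entry of $M$ in row $(\omega,G)$ and column $(\omega',G')$ is $1$ if and only if some assignment of $X(\omega)\cup X(\omega')$ fulfills both.
\end{definition}

The zeros of $M$ play the role of the edges in the graph of Feige, Goldwasser, Lov\'asz, Safra and Szegedy \cite{FGLSS96}. The arrangement in $K$ blocks, each hidden from a different player, comes from the direct sum construction of Chan \cite{C16}. The use of a curve $y\mapsto G(\cdot,y)$ to hide them is in the spirit of Beaver and Feigenbaum \cite{BF90}.

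\medskip
We add zero rows and columns to make the order of $M$ the next power of two, say $2^n$. There are $(27\cdot29m)^{BK}$ frames, and $W(\omega)$ has dimension at most $(d+1)(29BK+1)^d=2^{O(\ell^3)}$. Thus
\begin{equation}\label{eq:size}
\log m\leq n\leq O(4^\ell\log m)+2^{O(\ell^3)}.
\end{equation}
Each entry is computed by trying at most $2^{58BK}=2^{O(n)}$ assignments, so $M$ can be written down in time $2^{O(n)}$.

\subsection{Covering by random solutions}

\begin{lemma}\label{lem:upper}
If $\Phi$ is satisfiable then $N(M)\leq\log n+O(\ell^5)$.
\end{lemma}

\begin{proof}
For a solution $a$ of $\calS$, let $I_a$ be the set of pairs $(\omega,G)$ that it fulfills. Then $I_a\times I_a$ is a rectangle of $M$. The condition $G(a,y)=0$ consists of $(d+1)r$ equations over $\F_2$, each of degree at most $d$ in $a$. By Lemma~\ref{lem:zk}, the rectangle of a random solution contains any given one of $M$ with probability at least $\rho=2^{-6d(d+1)r}$. If we take $2n/\rho$ independent random solutions, the expected number of uncovered ones is at most $4^ne^{-2n}<1$. Hence $\br(M)\leq2n/\rho$, and $\log(1/\rho)=O(\ell^5)$.
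\end{proof}

\section{Lower bound for unsatisfiable formulas}\label{sec:lower}

In this section $\Phi$ is far. Choose a uniform frame $\omega$ and, if it is scattered, a uniform $G\in W(\omega)$. The {\em weight} of a set $I$ of rows is the probability that $\omega$ is scattered and $(\omega,G)\in I$. We fix a set $I$ such that $I\times I$ is a rectangle of $M$, and we show that its weight is very small.

\subsection{Views and lists}

The {\em $j$th view} $\omega_j$ of a frame consists of the sequence of marked variables of block $j$, and of the equations of all the other blocks {\em without their marks}. Let $\xi$ be the $j$th view of a scattered frame. It determines $X_j$, and also the non-empty set $Z(\xi)\subseteq\F_2^{X_j}$ of solutions of its equations. Put
\[
\calA_{j,\xi}=\{G_j:(\omega,G)\in I,\ \omega_j=\xi\}\subseteq\calP(X_j).
\]
Any two members of $I$ are fulfilled by a common assignment, so any two members of $\calA_{j,\xi}$ have a common zero in $Z(\xi)$. This family is therefore agreeing, and we let $L_{j,\xi}$ be a list given by Theorem~\ref{thm:list}. For a sequence $\xi$ that is not the $j$th view of a scattered frame, the list is empty.

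\medskip
A scattered frame $\omega$ is {\em linked} if, for some $j\neq j'$, a point of $L_{j,\omega_j}$ and a point of $L_{j',\omega_{j'}}$ coincide on $X_j\cap X_{j'}$.

\begin{lemma}\label{lem:linked}
A uniform frame is scattered and linked with probability at most $2^{-K}$.
\end{lemma}

\begin{proof}
Fix $j\neq j'$, and condition on all the blocks except block $j$. Regard block $j$ as a pair of questions in the repeated game. The first player receives its equations, and so knows $\omega_{j'}$. The second receives its marked variables, and so knows $\omega_j$. Each player picks a uniform point of the corresponding list and answers according to it, or answers arbitrarily if the list is empty. The point of the first player satisfies the equations of block $j$, and the marked variables of that block lie in $X_j\cap X_{j'}$. So if the frame is linked through $j$ and $j'$, they win with probability at least $1/K^2$. By \eqref{eq:raz}, this case occurs with probability at most $K^22^{-2K}$. Summing over the pairs gives at most $K^42^{-2K}\leq2^{-K}$.
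\end{proof}

\subsection{Independence in a frame that is not linked}

\begin{lemma}\label{lem:indep}
Let $\omega$ be a scattered frame, and let $G$ be uniform in $W(\omega)$. Then each $G_j$ is uniform in $\calP(X_j)$. If $\omega$ is not linked, then the values $G_j(a)$, for $j\in[K]$ and $a$ a point of $L_{j,\omega_j}$, are independent and uniform in $\F_q$.
\end{lemma}

\begin{proof}
Let $\mu\subseteq X_j$ be a monomial of degree at most $d$. It intersects at most $d$ of the disjoint sets $Y_i$, and it does not intersect $Y_j$. So $p_\mu(y_j)$ can take any value. The linear map $G\mapsto G_j$ is thus onto $\calP(X_j)$, which proves the first assertion.

\medskip
For the second, we show that the linear forms $G\mapsto G_j(a)$ are independent. It is enough to find, for every non-empty set $\Sigma$ of such pairs $(j,a)$, some $G\in W(\omega)$ with $G_j(a)\neq0$ for exactly one pair of $\Sigma$.

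\medskip
Suppose that $|\Sigma|\geq2$. Since $\omega$ is not linked, any two pairs of $\Sigma$ give different values to some variable $x$ on which both are defined. Choose such an $x$, and let $c\in\F_2$ be a value of $x$ that is least frequent among the pairs defined on $x$. Consider the factor
\[
\begin{cases}
(x+c+1)(y-y_i)&\text{if $x\in Y_i$ for some $i$,}\\
x+c+1&\text{if $x$ is marked.}
\end{cases}
\]
At $y=y_j$ and at the point $a$, this factor is non-zero if and only if $x\in X_j$ and $a_x=c$. The pairs with this property form a non-empty subset of $\Sigma$ of size at most $|\Sigma|/2$, and we repeat the argument on that subset.

\medskip
As $|\Sigma|\leq K^2$, a single pair remains after at most $2\ell$ steps. Let $G$ be the product of the factors, reduced by $x^2=x$. Its degrees in $y$ and in the variables of $X(\omega)$ are at most $2\ell\leq d$. A monomial containing a variable of $Y_i$ has a coefficient divisible by $y-y_i$. Hence $G\in W(\omega)$, and $G$ has the required property.
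\end{proof}

\subsection{Weight of a rectangle}

\begin{lemma}\label{lem:lower}
If $\Phi$ is far then $N(M)\geq2^{\ell-1}$.
\end{lemma}

\begin{proof}
Fix a scattered frame $\omega$ that is not linked. If $(\omega,G)\in I$, then either some $G_j$ belongs to $\calA_{j,\omega_j}$ without meeting $L_{j,\omega_j}$, or every $G_j$ meets its list. By Theorem~\ref{thm:list} and Lemma~\ref{lem:indep}, the first event has probability at most $K2^{-K}$, and the second has probability at most $(2K/q)^K\leq2^{-K}$. Adding the bound of Lemma~\ref{lem:linked}, we find that $I$ has weight at most $(K+2)2^{-K}$.

\medskip
Now let $\omega$ be any scattered frame, and fix a solution $a$ of its equations. Since $p_\emptyset$ is unconstrained, $G(a,y)$ is a uniform polynomial of degree at most $d$, and it is zero with probability $q^{-(d+1)}$. So the rows whose diagonal entry is $1$ have weight at least $q^{-(d+1)}/2$. If $I_1\times I_2$ is a rectangle, the diagonal entries that it covers are those of $I=I_1\cap I_2$, and $I\times I$ is a rectangle. Consequently
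\[
\br(M)\geq\frac{2^K}{2(K+2)q^{d+1}}\geq2^{K/2},
\]
because $\log q^{d+1}=O(\ell^3)$ and $K=2^\ell$.
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

The two bounds combine as follows.

\begin{theorem}[Gap for nondeterministic communication]\label{thm:main}
There is a deterministic algorithm that maps a 3-CNF formula of size $m$, in time $m^{(\log m)^{o(1)}}$, to a total Boolean matrix $M$ of order $2^n$, with $n\geq\log m$, such that:
\begin{enumerate}
\item if the formula is satisfiable then $N(M)=O(\log n)$;
\item if the formula is not satisfiable then $N(M)\geq2^{(\log n)^{1/5}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply the reduction to regular formulas, and take disjoint copies if necessary. We may then assume that the formula is regular, that it is satisfiable or far, and that $m$ is its number of clauses and is large. Put $x=(\log\log m)^{1/5}$ and $\ell=\lceil x\rceil+2$. Then $m\geq K^5$, and \eqref{eq:size} gives $\log m\leq n=O(4^\ell\log m)$. The running time is thus $2^{O(n)}=m^{(\log m)^{o(1)}}$, and
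\[
x^5\leq\log n\leq x^5+2\ell+O(1)\leq(x+1)^5.
\]
The lower bound on $\log n$ gives $\ell^5=O(\log n)$, so the first item follows from Lemma~\ref{lem:upper}. The upper bound gives $\ell-1\geq(\log n)^{1/5}$, so the second follows from Lemma~\ref{lem:lower}.
\end{proof}

This answers the question of the introduction.

\begin{corollary}\label{cor:measure}
Suppose that $\NP\not\subseteq\QP$. There is no parameter $\Lambda(M)\geq0$, computable in time quasi-polynomial in the size of $M$, such that for some polynomial $p$ and all matrices $M$ of order $2^n$,
\[
\Lambda(M)\leq p\big(N(M)+\log n\big)\qquad\text{and}\qquad N(M)\leq p\big(\Lambda(M)+\log n\big).
\]
The same holds if $p$ is allowed to be quasi-polynomial.
\end{corollary}

\begin{proof}
Let $p(x)=2^{(\log(x+2))^c}$, and apply Theorem~\ref{thm:main}. In the first case, $\Lambda(M)\leq2^{(\log\log n)^{O(1)}}$. In the second, $\Lambda(M)\geq2^{(\log n)^{1/(5c)}}-\log n-2$. For large $n$ these ranges are disjoint, so 3SAT would be in $\QP$.
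\end{proof}

Since the reduction is deterministic, it also applies to lower bound methods that merely have short certificates. Suppose that some sound proof system, with proofs checkable in quasi-polynomial time, certified a bound $N(M)\geq(\log n)^2$ for every large matrix with $N(M)\geq2^{(\log n)^{1/5}}$. Then unsatisfiability would be decidable in nondeterministic quasi-polynomial time.

\begin{corollary}\label{cor:cover}
Suppose that $\NP\not\subseteq\QP$, and let $c$ be a constant. No quasi-polynomial time algorithm approximates the Boolean rank of a matrix of order $R$ within a factor
\[
2^{(\log(\mathrm{OPT}\cdot\log R))^c},
\]
where $\mathrm{OPT}$ is the optimum. The same is true of the biclique cover number of a bipartite graph, and of the edge clique cover number of a graph, on $R$ vertices.
\end{corollary}

\begin{proof}
In the first case of Theorem~\ref{thm:main}, $\br(M)=n^{O(1)}$, and the algorithm would return a value at most $2^{(\log n)^{O(1)}}$. In the second case, $\br(M)\geq2^{2^{(\log n)^{1/5}}}$, which is larger for large $n$.

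\medskip
The biclique cover number of the bipartite graph with matrix $M$ is $\br(M)$. If both sides of this graph are turned into cliques, then the row--column edges of any clique form a rectangle. So the edge clique cover number of the resulting graph lies between $\br(M)$ and $\br(M)+2$, and the same argument applies.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} excludes every polynomial relation, but its gap is smaller than the largest conceivable one. The exponent $1/5$ can probably be improved. A more serious limitation is that polynomials of degree at least $\log K$ in at least $K$ variables already have $K^{\Omega(\log K)}$ coefficients, so this code cannot give a gap beyond $2^{O(\sqrt{\log n})}$. {\em Is it hard to distinguish $N(M)\leq(\log n)^{O(1)}$ from $N(M)\geq n^{\Omega(1)}$?}

\medskip
Our reduction takes slightly more than polynomial time, because a frame consists of $\Theta(K^2)$ independent equations and $K$ must grow with $m$. {\em Does Corollary~\ref{cor:measure} hold for polynomial time parameters under the sole assumption $\mathrm{P}\neq\NP$?}

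\medskip
Finally, the rectangles used in Lemma~\ref{lem:upper} overlap, and we have no bound on the number of rectangles needed to cover the zeros. The proof therefore says nothing about deterministic communication, where an analogue of Corollary~\ref{cor:measure} would contradict the log-rank conjecture.

\end{document}
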